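\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\Lo}{\otimes^{\mathbf{L}}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\oR}{\overline{R}}

\title{Rasmussen invariants are PSPACE-complete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that it is PSPACE-complete to decide whether the Rasmussen invariant of a knot vanishes. The same holds for the HOMFLY-PT $S$-invariant and for the $\sll(N)$ concordance invariants. This remains true for diagrams of bounded girth, for which the HOMFLY-PT polynomial can be computed in polynomial time.
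\end{abstract}

\maketitle

\section{Introduction}

This paper determines how hard it is to compute the concordance homomorphisms that come from Khovanov-Rozansky homology. By a {\em potential} we mean a monic polynomial $f=\partial W\in\C[x]$ of degree $N\ge 2$ with distinct roots, one of which is $0$. Lewark and Lobb \cite{LL} associate to it a concordance homomorphism $s_f$, whose absolute value is a lower bound for the slice genus. We normalize it to be $1$ on the positive trefoil. The Rasmussen invariant \cite{RasSlice} is $s=2s_{x^2-x}$, and $f=(x+1)^N-1$ gives the invariants of Lobb \cite{Lobb} and Wu \cite{Wu}. The $S$-invariant of HOMFLY-PT homology \cite{DGR,RasDiff} is a limit of such invariants. By \cite[Proposition 2.13]{CG}, every knot $K$ satisfies
\begin{equation}
\label{eq: S}
S(K)=-2s_{x^N-x}(K)\quad\text{for all sufficiently large } N.
\end{equation}

In many examples these invariants are easy to find. Chandler and Gorsky \cite{CG} showed that for all knots in the dataset of Nakagane and Sano \cite{NS} one can read off $S$, and $s_{x^N-x}$ for $N\ge 3$, from the ranks of triply graded homology. They also pointed out the use that an efficient method for computing $s_f$ would have. There are closed formulas for special families \cite{Lewark,BS}. There are also scanning algorithms \cite{BN,LL,Sch} which work well in practice when the diagram has small {\em girth}, that is, meets every vertical line in few points. For bounded girth the HOMFLY-PT polynomial can be computed in polynomial time \cite{Burton}.

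Our main result says that these invariants can simulate any computation in polynomial space, even when the girth is bounded.

\begin{theorem}
\label{thm: intro main}
There is a constant $w$ with the following property. For every language $\mathcal L$ in $\mathrm{PSPACE}$ there is a polynomial time algorithm which turns a word $u$ into a diagram of a knot $K_u$, of girth at most $w$, such that for every potential $f$
$$
s_f(K_u)=\begin{cases}0 & \text{if } u\in\mathcal L,\\ 1 & \text{if } u\notin\mathcal L.\end{cases}
$$
\end{theorem}

Theorem \ref{thm: intro main} is proved in Section \ref{sec: knots}. Together with \eqref{eq: S} and the upper bound in Section \ref{sec: appendix}, it gives the following.

\begin{theorem}
\label{thm: intro complete}
Let $\nu$ be the Rasmussen invariant, the $S$-invariant, or $s_f$ for a fixed potential with algebraic coefficients. Deciding from a knot diagram whether $\nu=0$ is $\mathrm{PSPACE}$-complete, both for arbitrary diagrams and for diagrams of girth at most $w$.
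\end{theorem}

Thus, unless $\mathrm{P}=\mathrm{PSPACE}$, no scanning algorithm runs in polynomial time for every fixed girth. Unless $\mathrm{NP}=\mathrm{PSPACE}$, the value of $\nu$ does not even have certificates that can be checked in polynomial time. Approximation is hard as well.

\begin{corollary}
Fix $\varepsilon>0$. It is $\mathrm{PSPACE}$-hard to compute $\nu$ from a diagram with $n$ crossings up to an error of $n^{1-\varepsilon}$.
\end{corollary}

Indeed, if the diagram of $K_u$ has $r$ crossings, one takes the connected sum of $m$ copies, where $m$ is polynomial in $r$ and $m>2(mr)^{1-\varepsilon}$.

The Jones polynomial is $\#\mathrm{P}$-hard \cite{JVW}, hence so is Khovanov homology, but this says nothing about $s$. The closest earlier result known to us is due to de Mesmay, Rieck, Sedgwick and Tancer \cite{dMRST}. They proved that the $4$-ball Euler characteristic of links with many components is NP-hard, and like them we use one small link for each variable and each clause of a formula. We do not know of an earlier hardness result for $s$, $S$ or $s_f$ of knots. We make no claim about the slice genus itself, or about knots of bounded braid index.

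The proof regards the complex of a link as an object of a derived category of modules. Joining components by highly twisted bands then computes a derived tensor product or a derived $\Hom$, according to the sign of the twisting (Proposition \ref{prop: bands}). This rests on Krasner's complex for antiparallel twists \cite{KrTwist}, and is close to Rozansky's idea that an infinite twist is a resolution \cite{Roz}. Full twists on three strands supply links whose homology offers a choice between two generators (Proposition \ref{prop: switch}). From these we build a knot for which $s_f$ tests whether two solutions of a Boolean formula can be joined by changing one variable at a time.

\section{Knots from formulas}
\label{sec: knots}

Here we state the two facts about link homology that we need, and deduce Theorem \ref{thm: intro main} from them by commutative algebra. Their proofs are given in Section \ref{sec: theory}. None of the links below depends on $f$.

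\subsection{Gradings and modules}

Fix a potential $f$ and put
$$
A=\C[t],\quad F(x)=t^Nf(x/t),\quad \CA=A[x]/(F),
$$
$$
F[x,y]=\frac{F(x)-F(y)}{x-y},\quad g(x)=F[x,0],\quad h=g(0).
$$
So $h$ is a nonzero multiple of $t^{N-1}$. We divide the usual $q$-grading by $2(N-1)$. Then $x$ and $t$ have degree $\frac{1}{N-1}$, while $F[x,y]$, $g$ and $h$ have degree $1$.

Every link has a base point. We index its components by a set $\{0\}\sqcup V$, where $0$ is the component with the base point, and write
$$
R=R_V=A[z_i: i\in V]/(F(z_i)),\qquad z_0=0,\qquad g_i=g(z_i).
$$
The reduced equivariant $\sll(N)$ complex of a link $L$ is an object $C(L)$ of the derived category of graded $R$-modules, see Section \ref{sec: dots}. Its cohomology is denoted by $H^i(L)$. We shift the $q$-grading so that $C(L)=R$ for the unlink. For the connected sum at base points and for the mirror image one has
\begin{equation}
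\label{eq: sum mirror}
C(L\# L')\simeq C(L)\otimes_A C(L'),\qquad C(\overline{L})\simeq \Hom_A(C(L),A)\{|V|\},
\end{equation}
where $\{k\}$ raises the $q$-degree by $k$.

For a knot $K$, the quotient of $H^0(K)$ by its torsion is a free $A$-module of rank one, and $s_f(K)$ is the degree of its generator. Setting $t=1$ recovers the definition by filtrations in \cite{LL,CG}. In particular,
\begin{equation}
\label{eq: ev}
s_f(K)=k\quad\text{if some degree preserving $A$-linear map $H^0(K)\to A$ has image } h^kA.
\end{equation}

\subsection{Forests, bands and switches}

Let $E$ be a collection of edges on the vertex set $\{0\}\sqcup V$. Parallel edges are allowed, and two of them form a cycle. Put
$$
\delta_E=\prod_{ij\in E}F[z_i,z_j],\qquad R/E=R/(z_i-z_j: ij\in E).
$$

\begin{lemma}
\label{lem: forests}
a) If $E$ is a forest, then the ideal $(\delta_E)$ is isomorphic to $R/E\{|E|\}$, and is the common annihilator of the elements $z_i-z_j$, $ij\in E$.

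b) If $E\sqcup E'$ is a forest, then multiplication $(\delta_E)\Lo_R(\delta_{E'})\to(\delta_{E\sqcup E'})$ is an isomorphism.

c) If $E$ is a tree containing $0$, then $\delta_E$ is the product of $g_i$ over its other vertices. If $E$ contains a cycle through $0$, then $\delta_E\in hR$.
\end{lemma}

\begin{proof}
Over the ring $A[y]/(F(y))$ the polynomial $F(x)=(x-y)F[x,y]$ is a product of two monic polynomials. So the $2$-periodic complex on $\CA\otimes_A\CA$ with differentials $x-y$ and $F[x,y]$ is exact, and the same holds after setting $y=0$. In particular, $\CA$ has the free bimodule resolution
\begin{equation}
\label{eq: P}
P=\left[\cdots\xrightarrow{x-y}\CA\otimes\CA\xrightarrow{F[x,y]}\CA\otimes\CA\xrightarrow{x-y}\CA\otimes\CA\right].
\end{equation}
Let $i,j$ lie in different components of a forest $E$, with $i$ not in the component of $0$. Then either $R/E$ is free over $R_{\{i,j\}}$, or it is free over $R_{\{i\}}$ and killed by $z_j$. In both cases the periodic complex with differentials $z_i-z_j$ and $F[z_i,z_j]$ is exact on $R/E$. Parts (a) and (b) follow by adding one edge at a time. Part (c) follows from $z_ig_i=0$, which gives $g_iF[z_i,z_j]=g_ig_j$ and $g_ig_jF[z_i,z_j]=hg_ig_j$, together with $g_i^2=hg_i$.
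\end{proof}

We will also use that $1,x,\ldots,x^{N-2},g$ is an $A$-basis of $\CA$, and that $(g)=Ag$. It follows that an ideal generated by products of distinct $g_i$ is a direct summand of $R$ as an $A$-module.

A full twist in an oriented band is called positive if its two crossings are positive.

\begin{proposition}
\label{prop: bands}
Attach disjoint oriented bands to $L$, one between the components $i$ and $j$ for each edge $ij$ of a forest $E$. Suppose that the resulting diagram has $r$ crossings. Let $L^{+}$ (respectively $L^-$) be obtained by inserting $r+2$ positive (respectively negative) full twists in each band. Then there are morphisms
$$
R/E\Lo_R C(L)\longrightarrow C(L^+),\qquad C(L^-)\longrightarrow \RHom_R\big((\delta_E),C(L)\big)
$$
in the derived category of graded $R/E$-modules. The first is an isomorphism on $H^i$ for $i\ge 0$, and the second for $i\le 0$.
\end{proposition}

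We refer to these as {\em long positive} and {\em long negative bands}. They may be knotted and linked in any way.

\begin{definition}
A {\bf switch} $\sigma$ is a pair of disjoint sets of edges $E^0,E^1$ of one of two types. In a {\bf star switch} the edges of $E^0\sqcup E^1$ join $0$ to distinct vertices. In a {\bf path switch} we have $E^0=\{ij\}$ and $E^1=\{jk\}$, where $i,j,k$ are distinct and $i,k\ne0$. We write $E^*=E^0\sqcup E^1$ and $I_\sigma=(\delta_{E^0},\delta_{E^1})$.
\end{definition}

Since $E^*$ is a forest, Lemma \ref{lem: forests}(a) gives an exact sequence
\begin{equation}
\label{eq: MV}
0\to(\delta_{E^*})\to(\delta_{E^0})\oplus(\delta_{E^1})\to I_\sigma\to 0.
\end{equation}

\begin{proposition}
\label{prop: switch}
Let $\sigma$ be a switch and $V$ the set of its nonzero vertices. There is a link $L_\sigma$ with components $\{0\}\sqcup V$ and with $H^i(L_\sigma)=0$ for $i>0$, and there are degree preserving morphisms
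$$
I_\sigma\longrightarrow C(L_\sigma),\qquad \mu_\sigma:H^0(L_\sigma)\longrightarrow R
$$
whose composition is the inclusion of $I_\sigma$. For a path switch $\mu_\sigma$ is an isomorphism onto $I_\sigma$. For a star switch the image of $\mu_\sigma$ is contained in $I_\sigma+hR$.
\end{proposition}

\subsection{Formulas}

A {\em formula} is a conjunction of distinct clauses with three literals each. A clause may repeat a literal, but may not contain a variable together with its negation. The formula has {\em width} at most $c$ if its variables are numbered so that any two in the same clause differ by at most $c$. Two solutions are {\em connected} if they are joined by a sequence of solutions in which one variable changes at each step.

\begin{theorem}[\cite{HD,vdZ}]
\label{thm: NCL}
For some constant $c$, it is $\mathrm{PSPACE}$-complete to decide whether two given solutions of a formula of width at most $c$ are connected.
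\end{theorem}

This is van der Zanden's theorem, based on \cite{Wrochna}, that the configuration-to-configuration problem of Hearn and Demaine is PSPACE-complete on cubic AND/OR constraint graphs of bounded bandwidth. The orientation of an edge is a variable, an OR vertex is one clause, and an AND vertex is two clauses with two distinct literals each.

A {\em marked formula} is a formula with two distinguished variables $a,b$ which has a solution with $a=1$. We call it {\em linked} if some solution with $a=1$ is connected to some solution with $b=1$.

Deciding this is PSPACE-hard in bounded width. Indeed, let $\alpha,\beta$ be solutions of a formula in variables $y_1,\ldots,y_n$. Insert new variables $a_i,b_i$ next to $y_i$, add the clauses$$
a_i\Rightarrow a_{i+1},\quad a_i\Rightarrow(y_i=\alpha_i),\quad b_i\Rightarrow b_{i+1},\quad b_i\Rightarrow(y_i=\beta_i),
$$
and put $a=a_1$, $b=b_1$. The new formula is linked if and only if $\alpha$ and $\beta$ are connected.

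We now translate a marked formula into switches. Let $V$ have one element for each occurrence of a literal in a clause, and two more elements $p,q$, which we regard as extra occurrences of the literals $a$ and $b$.
\begin{itemize}
\item A variable gives the star switch in which $E^\epsilon$ joins $0$ to those of its occurrences that are false when the variable equals $\epsilon$.
\item A clause with occurrences $i,j,k$ gives the path switch $(\{ij\},\{jk\})$.
\end{itemize}
Let $\Sigma$ be the set of these switches. A {\em state} is an element $v\in\{0,1\}^\Sigma$. A {\em transition} is an element $v\in\{0,1,*\}^\Sigma$ with exactly one $*$, and it joins the two states obtained by replacing $*$ with $0$ or $1$. In both cases we put $G_v=\bigsqcup_\sigma E_\sigma^{v_\sigma}$, and call $v$ {\em legal} if $G_v$ is a forest. The edges coming from clauses form disjoint paths, so every cycle of $G_v$ passes through $0$. By Lemma \ref{lem: forests}(c),
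\begin{equation}
\label{eq: illegal}
\delta_{G_v}\in hR\quad\text{if $v$ is illegal}.
\end{equation}

\begin{lemma}
\label{lem: legal}
There is a legal state $v$ with $p$ isolated in $G_v$. The formula is linked if and only if some such state is joined by legal transitions to a legal state in which $q$ is isolated.
\end{lemma}

\begin{proof}
For a clause with occurrences $i,j,k$, let $Z\subset\{i,j,k\}$ consist of those joined to $0$ by an edge. Legality can be checked one clause at a time. It means that $\{i,j\}\not\subset Z$, $\{j,k\}\not\subset Z$ or $|Z|\le 1$, according to whether the switch of the clause is set to $0$, $1$ or $*$. Hence the variables in a legal state form a solution, and every solution extends to a legal state. The vertex $p$ is isolated exactly when $a=1$, and $q$ exactly when $b=1$. This proves the first claim and the ``if'' part of the second.

For the converse we must lift a step between solutions, starting from a given legal state. In each clause containing the variable that changes, the set $Z$ either shrinks or grows. If it grows, then $|Z|\le1$ before the step, so we can first move the switch of this clause legally to a position that suits the new $Z$. After this the transition of the variable is legal, because in each clause it uses the larger of the two sets.
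\end{proof}

\subsection{The link of a formula}

Take the connected sum of the links $L_\sigma$, $\sigma\in\Sigma$, at their base points. Each $i\in V\setminus\{p,q\}$ labels two components, one from a variable and one from a clause. Join each such pair by a long positive band, and call the result $L_1$. Its components are indexed by $\{0\}\sqcup V$. From now on $R=R_V$, and we extend all $I_\sigma$ and $C(L_\sigma)$ to $R$ by extension of scalars. Put
$$
\oR=R/hR,\qquad \omega=\prod_{i\ne p,q}g_i,\qquad J=(\omega g_p,\omega g_q)\subset R.
$$

\begin{proposition}
\label{prop: L1}
There is a degree preserving morphism $\mu:C(L_1)\to R$ with the following properties, where all factorizations are in the derived category.

a) The map $J\to R$ given by multiplication by $g_q$ factors through $\mu$.

b) If the formula is linked, then the inclusion $J\to R$ factors through $\mu$.

c) If the formula is not linked, then the reduction $C(L_1)\to\oR$ of $\mu$ factors through the sum map $g_p\oR\oplus g_q\oR\to\oR$.
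\end{proposition}

\begin{proof}
By \eqref{eq: sum mirror} and Proposition \ref{prop: bands}, the derived tensor product of the $C(L_\sigma)$ over $R$ maps to $C(L_1)$, and this map is an isomorphism on $H^i$ for $i\ge0$. Therefore $H^i(L_1)=0$ for $i>0$, and $H^0(L_1)=\bigotimes_\sigma H^0(L_\sigma)$. Let $\mu$ be the projection $C(L_1)\to H^0(L_1)$ followed by $\bigotimes\mu_\sigma$.

For a legal state or transition $v$, Lemma \ref{lem: forests}(b) and Proposition \ref{prop: switch} give a morphism
$$
\iota_v:(\delta_{G_v})\simeq{\bigotimes_\sigma}^{\mathbf L}\big(\delta_{E^{v_\sigma}_\sigma}\big)\longrightarrow{\bigotimes_\sigma}^{\mathbf L}I_\sigma\longrightarrow C(L_1)
$$
such that $\mu\iota_v$ is the inclusion. If $v$ is an end of a legal transition $v'$, then $\iota_{v'}$ is the restriction of $\iota_v$.

Any forest extends to a spanning tree, so $(\omega g_pg_q)\subset(\delta_{G_v})$ by Lemma \ref{lem: forests}(c). In the same way $(\omega g_q)\subset(\delta_{G_v})$ if $p$ is isolated, and $(\omega g_p)\subset(\delta_{G_v})$ if $q$ is isolated. Since $g_qJ\subset(\omega g_q)$, part (a) follows from Lemma \ref{lem: legal}.

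For (b), take the path given by Lemma \ref{lem: legal}. The restriction of $\iota_v$ to $(\omega g_pg_q)$ is constant along it. So its two ends give morphisms from $(\omega g_q)$ and $(\omega g_p)$ to $C(L_1)$ which agree on $(\omega g_pg_q)$. By the exact sequence
$$
0\to(\omega g_pg_q)\to(\omega g_p)\oplus(\omega g_q)\to J\to0
$$
they extend to $J$. The composition of this extension with $\mu$ is a map of modules which agrees with the inclusion on both generators.

For (c), note that $\mu_\sigma$ induces a map $H^0(L_\sigma)\to I_\sigma/hI_\sigma$. For a star switch this uses the equality $I_\sigma\cap hR=hI_\sigma$, which holds because $I_\sigma$ is an $A$-summand of $R$. Thus the reduction of $\mu$ factors through the multiplication map
$$
M=\bigotimes_\sigma I_\sigma/hI_\sigma\longrightarrow\oR.
$$
By \eqref{eq: MV}, the $\oR$-module $M$ has one generator $m_v$ for each state, and $m_v\mapsto\delta_{G_v}$. The relations are of two kinds. First, $(z_i-z_j)m_v=0$ for $ij\in G_v$. Second, if $v$ is a transition at the switch $\sigma$ with ends $v^0$ and $v^1$, then
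\begin{equation}
\label{eq: relation}
\delta_{E^1_\sigma}\,m_{v^0}=\delta_{E^0_\sigma}\,m_{v^1}.
\end{equation}

Let $\mathcal K$ be the set of states that can be reached by legal transitions from a legal state with $p$ isolated. Put $\lambda(m_v)=\delta_{G_v}$ for $v\in\mathcal K$, and $\lambda(m_v)=0$ otherwise. This respects the relations of the first kind. It respects \eqref{eq: relation} for a legal transition, since both ends or neither lie in $\mathcal K$. For an illegal transition both sides of \eqref{eq: relation} are sent to zero, by \eqref{eq: illegal}. So $\lambda:M\to\oR$ is well defined.

Since the formula is not linked, every state in $\mathcal K$ contains the edge $0q$, and $\lambda$ takes values in $g_q\oR$. Every state outside $\mathcal K$ is illegal or contains the edge $0p$, so the multiplication map minus $\lambda$ takes values in $g_p\oR$.
\end{proof}

\subsection{The knot of a formula}

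Let $T$ be the link of the path switch $(\{p0\},\{0q\})$. In the connected sum $L_1\#\overline T$, use long negative bands to join the two components labeled $p$, the two components labeled $q$, and each $i\in V\setminus\{p,q\}$ to $0$. This gives a link $L_2$ with components $0,p,q$. Finally, join $p$ and $q$ to $0$ by long positive bands, and call the resulting knot $K$.

\begin{theorem}
\label{thm: K}
If the formula is linked then $s_f(K)=0$, and otherwise $s_f(K)=1$.
\end{theorem}

\begin{proof}
Write $R'=R_{\{p,q\}}$. For a complex $Q$ of $R$-modules put
$$
\Phi(Q)=H^0\left(A\Lo_{R'}\RHom_R(J,Q)\right).
$$
The algebra $R$ is Frobenius over $A$, and $J$ is an $A$-summand of it. So $\RHom_R(J,R)$ is concentrated in cohomological degree $0$ and is generated by the inclusion. It equals $R/\mathrm{Ann}(J)=R'/(z_pz_q)$. Hence $\Phi(R)=A$, with the inclusion corresponding to $1$. In the same way $\Phi(\oR)=A/hA$.

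Let $\omega C(T)$ denote $C(T)\{\deg\omega\}$, with $z_i$ acting by zero for $i\ne p,q$. By \eqref{eq: sum mirror} and Proposition \ref{prop: bands} we have morphisms
$$
A\Lo_{R'}C(L_2)\longrightarrow C(K),\qquad C(L_2)\longrightarrow\RHom_R\big(\omega C(T),C(L_1)\big),
$$
and both are isomorphisms on $H^0$. By Proposition \ref{prop: switch}, $J$ is a retract of $\omega C(T)$. Restricting to $J$ and applying $\mu$ gives a degree preserving map
$$
\ev:H^0(K)\longrightarrow\Phi(C(L_1))\longrightarrow\Phi(R)=A.
$$
Composing with the retraction, any morphism $\phi:J\to C(L_1)$ gives a class in $H^0(L_2)$, and so in $H^0(K)$. The value of $\ev$ on it is the class of $\mu\phi$. By Proposition \ref{prop: L1}(a) the image of $\ev$ contains $g(0)=h$. By Proposition \ref{prop: L1}(b) it contains $1$ if the formula is linked.

In view of \eqref{eq: ev}, it remains to show that $\ev$ vanishes modulo $h$ if the formula is not linked. By Proposition \ref{prop: L1}(c) and the symmetry between $p$ and $q$, it is enough to prove that
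\begin{equation}
\label{eq: zero}
\Phi(g_q\oR)\longrightarrow\Phi(\oR)\quad\text{is zero.}
\end{equation}
Define $\Phi'$ like $\Phi$, with $J$ replaced by its submodule $J'=(\omega g_p)$. This module is free of rank one over $R_{\{q\}}$ and is killed by the other variables. Therefore
$$
\RHom_R(J',\oR)=\oR_{\{q\}},\qquad \RHom_R(J',g_q\oR)=g_q\oR_{\{q\}},
$$
where $\oR_{\{q\}}=R_{\{q\}}/(h)$, and both are concentrated in cohomological degree $0$. By the first equality, the restriction $\Phi(\oR)\to\Phi'(\oR)=A/hA$ is an isomorphism. Modulo $h$ the element $g_q$ is divisible by $z_q$, so $\Phi'(g_q\oR)\to\Phi'(\oR)$ is zero. This proves \eqref{eq: zero}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: intro main}]
By Theorem \ref{thm: NCL} and the discussion after it, we can turn $u$ into a marked formula of bounded width which is linked exactly when $u\in\mathcal L$. Let $K_u$ be its knot. By Theorem \ref{thm: K}, we only need to draw it.

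Each variable has a bounded number of occurrences, so the links $L_\sigma$ come from a finite list. Place them along a horizontal circle in the order of the variables, with each clause next to its first variable and $\overline T$ next to $a$ and $b$. Each band then joins two pieces at a bounded distance in this order, and a bounded number of bands end on each piece. Draw the bands one after another, each passing over what is already drawn, and insert the twists in horizontal parts of the bands. The girth is then bounded. The construction has three rounds of bands. In each round the number of twists in a band is $r+2$, where $r$ is the number of crossings before twisting. So the diagram has polynomial size and can be written down in polynomial time.
\end{proof}

\section{Bands and twists}
\label{sec: theory}

We now prove Propositions \ref{prop: bands} and \ref{prop: switch}.

\subsection{Equivariant complexes}

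We use the equivariant version \cite{KrEq} of Khovanov-Rozansky homology \cite{KR1}, with $\partial W$ equal to $F(x)$. See \cite{RW,ETW} for its description by foams. We need the following standard properties. We omit most shifts of the $q$-grading, and underline cohomological degree $0$.

\begin{enumerate}
\item An oriented tangle diagram gives a bounded complex of webs. This is compatible with planar gluing, and Reidemeister moves give homotopy equivalences. After idempotent completion the category of webs is Krull-Schmidt. Every point of the diagram gives an action of $\CA$, called a {\em dot}. For a link diagram the chain groups are free over $\CA$ at each point.
\item The complexes of the positive and negative crossing are
$$
\big[B\xrightarrow{b}\underline{O}\{\tfrac12\}\big],\qquad \big[\underline{O}\{-\tfrac12\}\xrightarrow{b^*}B\big],
$$
where $O$ is the oriented resolution and $B$ has a thick edge. Up to sign, $bb^*$ and $b^*b$ equal the difference of the dots at the two ends of either strand. If $x_1,x_2$ are the dots on the two edges entering the thick edge, then $F[x_1,x_2]=0$ on $B$.
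\item A circle contributes a factor $\CA\{-\frac12\}$. A saddle has degree $\frac12$, and acts on circles, up to sign, by multiplication or by the bimodule map $1\mapsto F[x,y]$. Morphisms between crossingless tangles are spanned by unions of discs with dots. In particular, if two such tangles differ by a saddle, then this saddle spans the morphisms of degree $\frac12$.
\item After inverting $t$, the homology of a link has a basis indexed by the labelings of its components by roots of $f$. The cohomological degree of a labeling is $-2$ times the sum of the linking numbers over pairs of components with different labels \cite{Gornik,LL}.
\end{enumerate}

The complex $C(L)$ is the quotient by the dot at the base point, shifted by $\{|V|/2\}$. Property (4) holds for it if the component $0$ is labeled by the root $0$. The two formulas in \eqref{eq: sum mirror} are the usual connected sum formula and the duality given by the foam pairing.

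\subsection{Moving the dots}
\label{sec: dots}

A choice of one dot on each component makes $C(L)$ a complex of $R$-modules. We will have to move these dots past crossings. For Khovanov homology this was done by Hedden and Ni \cite{HN}.

\begin{lemma}
\label{lem: dots}
The object $C(L)$ of the derived category of $R$-modules is a link invariant. Given any finite set of points on a diagram, the complex with the action of their dots is quasi-isomorphic to $C(L)$, with a dot on component $i$ acting as $z_i$.
\end{lemma}

\begin{proof}
Let $x,x'$ be the dots on a strand before and after a crossing. By (2), the reversed differential of this crossing gives a homotopy $\xi$, equal to $\pm b^*$ or $\pm b$, such that
$$
[d,\xi]=x-x',\qquad \xi^2=0,\qquad F[x,x']\,\xi=0.
$$
The last equation holds because $\xi$ commutes with dots, and on $O$ the dots $x,x'$ are equal to $x_1,x_2$ in some order. So the complex is a dg module over $(\CA\otimes\CA)[\xi]/(\xi^2,F[x,x']\xi)$. This dg algebra is free over each copy of $\CA$. By the exactness of \eqref{eq: P}, its projection to $\CA$ is a quasi-isomorphism.

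Cut each component at one point, and take the tensor product of these algebras along the resulting arcs. All the homotopies anticommute, so this tensor product acts on the complex. Setting the dot at the base point equal to zero, we get a dg algebra $\mathcal E$ which acts on $C(L)$, contains all the dots, and maps quasi-isomorphically to $R$. The resulting equivalence between the derived categories of $\mathcal E$ and $R$ proves the second claim. Invariance follows, since we may put the dots outside the region of a Reidemeister move.
\end{proof}

\subsection{Long bands}

Let $c$ be the positive full twist on two antiparallel strands, let $\one$ be the identity tangle, and let $e$ consist of a cap and a cup, with dots $x$ and $y$. By a theorem of Krasner \cite{KrTwist},
\begin{equation}
\label{eq: Krasner}
c^k\simeq\Big[\one\xrightarrow{\text{saddle}}e\xrightarrow{x-y}e\xrightarrow{F[x,y]}\cdots\xrightarrow{F[x,y]}e\xrightarrow{x-y}\underline{e}\{\tfrac12\}\Big],
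\end{equation}
with $2k$ copies of $e$. See \cite[Section 5]{LL} for the equivariant setting. The general case follows from the case $k=1$. Indeed, multiply \eqref{eq: Krasner} by $c$ and use $ce\simeq e$. The only new differential is a nonzero endomorphism of $e$ of degree $1$ which is killed by $x-y$, and so is a multiple of $F[x,y]$.

\begin{proof}[Proof of Proposition \ref{prop: bands}]
The composition of two saddles $e\to\one\to e$ is $\pm F[x,y]$, and the saddle $e\to\one$ kills $x-y$. Hence there is a chain map from the infinite complex $P\otimes_{\CA\otimes\CA}e$ to \eqref{eq: Krasner}. It is the identity in degrees greater than $-2k$, and a saddle in degree $-2k$.

Take $k=r+2$ and apply this map in every band. Replacing each twist region by $e$ gives a diagram of $L$ with $r$ crossings. Tensoring its complex with one copy of $P$ for each band gives $R/E\Lo_RC(L)$, by Lemmas \ref{lem: dots} and \ref{lem: forests}. This defines the first morphism. The shift $\{\frac12\}$ in \eqref{eq: Krasner} is canceled by the change in the number of components. A term of degree at most $-2k$ in some band has total degree at most $r-2k\le-4$. So our chain map is an isomorphism on the chain groups of degree greater than $-4$.

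For negative twists all arrows are reversed, and the shift is $\{-\frac12\}$. Tensoring with $P$ is replaced by $\Hom_{\CA\otimes\CA}(P,-)$, and each band contributes the total shift $\{-1\}$. By Lemma \ref{lem: forests}(a) this gives the second morphism.
\end{proof}

\subsection{The full twist on three strands}

Orient three vertical strands up, down and up. Let $\Theta$ be the full twist in which the four crossings involving the middle strand are positive. The other two crossings are negative. Let $e_1$ and $e_2$ be the cap and cup on the first two and the last two strands. The tangle $\Theta e_i$ is isotopic to $e_i$, so the saddle $e_i\to\one$ gives a chain map of degree $\frac12$
$$
u_i:e_i\simeq\Theta e_i\longrightarrow\Theta.
$$
For $N=2$, the next lemma is a small case of the structure of full twists used in \cite{Roz}.

\begin{lemma}
\label{lem: Theta}
a) Let $w$ be $e_1e_2$ or $e_2e_1$. The two maps $w\xrightarrow{\text{saddle}}e_i\xrightarrow{u_i}\Theta$, $i=1,2$, are homotopic up to a nonzero scalar.

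b) The complex $\Theta$ is homotopy equivalent to a complex in degrees $\le0$ whose term of degree $0$ is $e_1\oplus e_2$, included by $(u_1,u_2)$.
\end{lemma}

\begin{proof}
a) The two compositions of saddles $w\to e_i\to\one$ agree up to sign, and so do the compositions $\Theta w\to\Theta e_i\to\Theta$. Multiplication by $\Theta$ is an equivalence of the homotopy category. So under $\Theta w\simeq w$ and $\Theta e_i\simeq e_i$, the map $\Theta w\to\Theta e_i$ becomes a nonzero morphism of degree $\frac12$. By (3), it is a nonzero multiple of the saddle.

b) Write $\Theta=\Lambda c$, where $c$ twists the first two strands, and in $\Lambda$ the third strand goes around the first two. Then $\Lambda e_1\simeq e_1$. The map $e_1\simeq ce_1\to c$ induced by the saddle is nonzero, so it is a nonzero multiple of the inclusion of the last term of \eqref{eq: Krasner}. Therefore the cone of $u_1$ is built from $\Lambda$, moved down by two cohomological degrees, and from $e_1$ in degree $-1$.

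The tangle $\Lambda$ has two negative crossings, so its complex lies in degrees $\le2$. The term of degree $2$ is $e_2$, with an extra circle attached to the first strand by two thick edges. By the digon relations \cite{KR1}, this is a sum of shifted copies of $e_2$.

It follows that the cone of $(u_1,u_2)$ is equivalent to a complex in degrees $\le0$ whose term of degree $0$ is a sum of copies of $e_2$. By symmetry, the same is true with $e_1$ in place of $e_2$. The term of degree $0$ of the minimal complex is a summand of both sums. Since $e_1$ and $e_2$ are indecomposable and are not shifts of each other, this term is zero. So the cone is equivalent to a complex in degrees $\le-1$, which proves (b).
\end{proof}

Suppose that a link $L$ is obtained from a crossingless diagram by inserting copies of $\Theta$. Replacing each copy by $e_1$ or $e_2$ gives a crossingless diagram $D$ and a chain map from its complex to $C(L)$. Let $u_D\in H^0(L)$ be the image of $1$. Every circle of $D$ contains an arc outside the twists, and by Lemma \ref{lem: dots} its dot acts on homology as one of the $z_i$. So Lemma \ref{lem: Theta}(b) shows that
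\begin{equation}
\label{eq: generate}
H^i(L)=0\ \text{ for } i>0,\qquad\text{and the classes $u_D$ generate $H^0(L)$ over $R$}.
\end{equation}

\subsection{Links of switches}

\begin{proof}[Proof of Proposition \ref{prop: switch} for a path switch]
Let $L_\sigma$ be the closure of $\Theta$, with strands labeled $i,j,k$. If $j\neq0$, add a split unknot carrying the base point. The closures of $e_1$, $e_2$ and $e_1e_2$ have complexes $R/E^0$, $R/E^1$ and $R/E^*$. Counting circles and saddles, we see that their generators are sent to classes of degree $1$, $1$ and $2$ in $C(L_\sigma)$. So we may identify them with $(\delta_{E^0})$, $(\delta_{E^1})$ and $(\delta_{E^*})$. Both saddles out of $e_1e_2$ split a circle, so up to sign they become the inclusions of these ideals. After rescaling $u_2$, Lemma \ref{lem: Theta}(a) and \eqref{eq: MV} give a morphism $I_\sigma\to C(L_\sigma)$. It is surjective on $H^0$ by \eqref{eq: generate}.

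The linking numbers of the pairs $ij$, $jk$, $ik$ are $1,1,-1$. So a labeling has degree $0$ exactly when $j$ has the same label as $i$ or as $k$. By (4) and \eqref{eq: MV}, the modules $H^0(L_\sigma)$ and $I_\sigma$ have the same rank over $A$. Since $I_\sigma$ has no torsion, $I_\sigma\to H^0(L_\sigma)$ is an isomorphism. Let $\mu_\sigma$ be its inverse.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: switch} for a star switch]
Let $E^1$ join $0$ to $a_1,\ldots,a_k$, and let $E^0$ join $0$ to $b_1,\ldots,b_l$. On a circle with base point $\bullet$ mark points in the cyclic order
$$
\bullet,\ a_1,\ldots,a_k,\ b'_1,\ldots,b'_l,\ a'_k,\ldots,a'_1,\ b_l,\ldots,b_1.
$$
Draw disjoint chords $a_ia'_i$ inside the circle and $b_jb'_j$ outside it. The ends of every inner chord separate the ends of every outer chord. Add a small circle just outside the large one at each $a_i$, and just inside it at each $b_j$. Prolong each chord into its small circle, so that it crosses three strands, and orient the small circle so that their directions alternate. Insert $\Theta$ along each prolonged chord, with the small circle as the first strand. This is the link $L_\sigma$. All its linking numbers are zero.

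For $U\subset V$, let $D_U$ be the diagram with $e_2$ at the elements of $U$ and $e_1$ at the others, and put $u_U=u_{D_U}$. In $D_U$ the large circle is surgered along the chords in $U$, and the small circles not in $U$ are merged with it. The large circle breaks into $|U|+1-2\gamma(U)$ circles, where $\gamma(U)=1$ if $U$ contains both an inner and an outer chord, and $\gamma(U)=0$ otherwise.

Let $i\in U$, and apply Lemma \ref{lem: Theta}(a) at the twist $i$ to the generator $1$. The saddle to $D_U$ splits off the small circle $i$, and contributes $F[z_i,0]=g_i$. The saddle to $D_{U\setminus i}$ merges two circles if $\gamma(U\setminus i)=\gamma(U)$. Otherwise it splits a circle, and contributes $F[0,0]=h$. So, up to a nonzero scalar,
\begin{equation}
\label{eq: star relation}
g_i\,u_U=h^{\gamma(U)-\gamma(U\setminus i)}\,u_{U\setminus i}.
\end{equation}
By \eqref{eq: generate} and \eqref{eq: star relation}, the $R[t^{-1}]$-module $H^0(L_\sigma)[t^{-1}]$ is generated by $u_V$. By (4) it has rank $N^{|V|}$ over $A[t^{-1}]$, so it is free over $R[t^{-1}]$. Define $\mu_\sigma:H^0(L_\sigma)\to R[t^{-1}]$ by $\mu_\sigma(u_V)=h^{\gamma(V)}$. After rescaling the classes $u_U$, equation \eqref{eq: star relation} gives
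$$
\mu_\sigma(u_U)=h^{\gamma(U)}\pi_U,\qquad\text{where}\quad \pi_U=\prod_{i\notin U}g_i.
$$
If $\gamma(U)=0$, then $\pi_U$ is divisible by $\delta_{E^0}$ or by $\delta_{E^1}$. Thus $\mu_\sigma$ takes values in $I_\sigma+hR$. It preserves degrees, because $u_\emptyset$ has degree $|V|$.

Now let $U$ be one of the sets $\{a_i,\ldots,a_k\}$ or $\{b_j,\ldots,b_l\}$, or the empty set. By the choice of cyclic order, every small circle not in $U$ is merged with the circle of $D_U$ that contains $\bullet$. So there is an $R$-linear chain map
$$
\iota_U:(\pi_U)\longrightarrow C(L_\sigma),\qquad \pi_U\mapsto u_U.
$$
Let $i$ be the first element of $U$. The tangles $e_1e_2$ and $e_2e_1$ attach the small circle $i$ on the two different sides of its chord. Choose the one which attaches it to the circle containing $\bullet$. Then $(\pi_{U\setminus i})$ maps $R$-linearly to the complex of this diagram, by $\pi_{U\setminus i}\mapsto1$. By Lemma \ref{lem: Theta}(a), the restriction of $\iota_U$ to $(\pi_{U\setminus i})$ is $R$-linearly homotopic to a scalar multiple of $\iota_{U\setminus i}$. Applying $\mu_\sigma$ shows that the scalar is $1$.

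Consequently the maps $\iota_{\{a_1,\ldots,a_k\}}$ and $\iota_{\{b_1,\ldots,b_l\}}$, which are defined on $(\delta_{E^0})$ and $(\delta_{E^1})$, both restrict to $\iota_\emptyset$ on $(\delta_{E^*})$. By \eqref{eq: MV} they extend to the required morphism $I_\sigma\to C(L_\sigma)$.
\end{proof}

\section{Examples}

\subsection{Example: one switch}

Let $T$ be the closure of $\Theta$ with the base point on the middle strand, so that $H^0(T)=(g_p,g_q)$. Join $p$ and $q$ to $0$ by long positive bands. The resulting knot has $H^0=A\otimes_R(g_p,g_q)$, which is generated in degree $1$. So $s_f=1$.

With long negative bands we get $H^0=\Hom\big((g_pg_q),C(T)\big)$ instead. This maps onto $\Hom\big((g_pg_q),R\big)=A$, because $g_pg_q\in(g_p,g_q)$. So $s_f=0$. Neither answer depends on the potential or on the position of the bands.

\subsection{Example: two variables}

The marked formula $\neg a\vee\neg b$ is linked, since its solutions $(1,0)$ and $(0,1)$ are connected through $(0,0)$. Its knot has $s=S=0$. Adding the clause $a\vee b$ removes the middle solution. The two ideals $(\omega g_p)$ and $(\omega g_q)$ still map to $C(L_1)$, but the maps no longer agree on the intersection. The knot now has $s=2$ and $S=-2$.

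\section{Appendix: computing in polynomial space}
\label{sec: appendix}

To finish the proof of Theorem \ref{thm: intro complete}, we show that $s_f$ and $S$ can be computed in polynomial space. The coefficients of $f$ lie in a fixed number field, so all linear algebra can be done over $\mathbb Q$.

By Vogel's algorithm \cite{Vogel} we may assume that the diagram is a closed braid, say with $r$ crossings. We use Rasmussen's complex \cite{RasDiff}, see also \cite[Sections 3.1 and 3.2]{CG}, with $t$ adjoined. It is a free module of rank $4^r$ over a polynomial ring in $O(r)$ variables, and its generators have degrees of size $O(r)$. So its part in any $q$-degree of size $O(r)$ has dimension at most exponential in $r$. The differentials are given by explicit local formulas, and each of their matrix entries can be computed in polynomial space.

The chain groups of $C(K)$ are free over $A$ on generators of degrees of size $O(r)$. Hence $|s_f(K)|=O(r)$, and the torsion of $H^0(K)$ is killed by $t^m$ for some $m=O(r)$. Thus $s_f(K)$ is the least degree in which multiplication by $t^m$ on $H^0(K)$ is nonzero. For each of the $O(r)$ possible degrees, this is decided by a bounded number of computations of kernels, images and ranks. Similarly, $-S(K)$ is the $a$-degree of the surviving generator in the $\sll(1)$ spectral sequence. This generator has $\sll(1)$ quantum degree $0$, and each possible $a$-degree is tested by a bounded number of computations of the same kind.

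Kernels, images and ranks of rational matrices can be computed by uniform circuits whose depth is polylogarithmic in the size of the input \cite{BGH,Mul}, and therefore in polylogarithmic space \cite{Borodin}. For matrices of exponential size this is polynomial space.

\begin{thebibliography}{99}

\bibitem{BN} D. Bar-Natan. Fast Khovanov homology computations. J. Knot Theory Ramifications 16 (2007).

\bibitem{BS} Y. Belousov, V. Stepaniuk. Explicit formula for the Rasmussen invariant of odd pretzel knots. arXiv:2610.24083.

\bibitem{Borodin} A. Borodin. On relating time and space to size and depth. SIAM J. Comput. 6 (1977).

\bibitem{BGH} A. Borodin, J. von zur Gathen, J. Hopcroft. Fast parallel matrix and GCD computations. Inform. and Control 52 (1982).

\bibitem{Burton} B. Burton. The HOMFLY-PT polynomial is fixed-parameter tractable. Proceedings of SoCG 2018.

\bibitem{CG} A. Chandler, E. Gorsky. Structures in HOMFLY-PT homology. arXiv:2209.13058.

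\bibitem{DGR} N. Dunfield, S. Gukov, J. Rasmussen. The superpolynomial for knot homologies. Experiment. Math. 15 (2006).

\bibitem{ETW} M. Ehrig, D. Tubbenhauer, P. Wedrich. Functoriality of colored link homologies. Proc. Lond. Math. Soc. 117 (2018).

\bibitem{Gornik} B. Gornik. Note on Khovanov link cohomology. arXiv:math/0402266.

\bibitem{HD} R. Hearn, E. Demaine. PSPACE-completeness of sliding-block puzzles and other problems through the nondeterministic constraint logic model of computation. Theoret. Comput. Sci. 343 (2005).

\bibitem{HN} M. Hedden, Y. Ni. Khovanov module and the detection of unlinks. Geom. Topol. 17 (2013).

\bibitem{JVW} F. Jaeger, D. Vertigan, D. Welsh. On the computational complexity of the Jones and Tutte polynomials. Math. Proc. Cambridge Philos. Soc. 108 (1990).

\bibitem{KR1} M. Khovanov, L. Rozansky. Matrix factorizations and link homology. Fund. Math. 199 (2008).

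\bibitem{KrTwist} D. Krasner. A computation in Khovanov-Rozansky homology. Fund. Math. 203 (2009).

\bibitem{KrEq} D. Krasner. Equivariant $sl(n)$-link homology. Algebr. Geom. Topol. 10 (2010).

\bibitem{Lewark} L. Lewark. Rasmussen's spectral sequences and the $\sll_N$-concordance invariants. Adv. Math. 260 (2014).

\bibitem{LL} L. Lewark, A. Lobb. New quantum obstructions to sliceness. Proc. Lond. Math. Soc. 112 (2016).

\bibitem{Lobb} A. Lobb. A note on Gornik's perturbation of Khovanov-Rozansky homology. Algebr. Geom. Topol. 12 (2012).

\bibitem{dMRST} A. de Mesmay, Y. Rieck, E. Sedgwick, M. Tancer. The unbearable hardness of unknotting. Adv. Math. 381 (2021).

\bibitem{Mul} K. Mulmuley. A fast parallel algorithm to compute the rank of a matrix over an arbitrary field. Combinatorica 7 (1987).

\bibitem{NS} K. Nakagane, T. Sano. Computations of HOMFLY homology. arXiv:2111.00388.

\bibitem{RasSlice} J. Rasmussen. Khovanov homology and the slice genus. Invent. Math. 182 (2010).

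\bibitem{RasDiff} J. Rasmussen. Some differentials on Khovanov-Rozansky homology. Geom. Topol. 19 (2015).

\bibitem{RW} L.-H. Robert, E. Wagner. A closed formula for the evaluation of foams. Quantum Topol. 11 (2020).

\bibitem{Roz} L. Rozansky. A categorification of the stable $SU(2)$ Witten-Reshetikhin-Turaev invariant of links in $S^2\times S^1$. arXiv:1011.1958.

\bibitem{Sch} D. Sch\"utz. A fast algorithm for calculating $S$-invariants. Glasg. Math. J. 63 (2021).

\bibitem{Vogel} P. Vogel. Representation of links by braids: a new algorithm. Comment. Math. Helv. 65 (1990).

\bibitem{Wrochna} M. Wrochna. Reconfiguration in bounded bandwidth and tree-depth. J. Comput. System Sci. 93 (2018).

\bibitem{Wu} H. Wu. On the quantum filtration of the Khovanov-Rozansky cohomology. Adv. Math. 221 (2009).

\bibitem{vdZ} T. van der Zanden. Parameterized complexity of graph constraint logic. Proceedings of IPEC 2015.

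\end{thebibliography}

\end{document}
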